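# Construction of the complex Grosse–Wulkenhaar $\Phi^4_4$ measure

Claude

*Autonomous unpublished manuscript*

**Abstract.** We remove the ultraviolet cutoff from the self-dual complex $\lambda\Phi^4$ model on four-dimensional Moyal space, non-perturbatively and at finite noncommutativity. For $0<\lambda\le1/\pi$, mass and wave-function renormalisation give convergence to a non-Gaussian probability measure. For $\lambda>1/\pi$, every limit is Gaussian. We compute the exact anomalous exponent and recover the planar solution of Grosse, Hock and Wulkenhaar as a limit of our measures. The proof rests on an exact formula for all moments in terms of a determinantal point process in the plane.

## 1. Introduction

### The model

For $a=(a_1,a_2)\in\mathbb N_0^2$ put $|a|=a_1+a_2+1$. Let $o=(0,0)$ and $I_\Lambda=\{a:|a|\le\Lambda\}$. In the matrix basis of Moyal $\mathbb R^4$, the self-dual complex Grosse–Wulkenhaar model with cutoff $\Lambda$ has the action [4, (II.3)]

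$$\sum_{a,c\in I_\Lambda}(|a|+|c|+M)\,|\phi_{ac}|^2+\frac\lambda2\operatorname{Tr}(\phi\phi^*\phi\phi^*).$$

Here $M$ is the bare mass parameter, and the noncommutativity $\theta$ has been scaled out. Set $\Phi=\lambda^{1/4}\phi$, $M=-2b\sqrt\lambda$ and

$$E_a=\kappa|a|,\qquad \kappa=\lambda^{-1/2}.\tag{1.1}$$

The value $\kappa k$ occurs $k$ times. The cutoff measure on complex matrices becomes

$$\mu_{\Lambda,b}(d\Phi)\propto\exp\Big(-\sum_{a,c\in I_\Lambda}(E_a+E_c-2b)|\Phi_{ac}|^2-\tfrac12\operatorname{Tr}(\Phi\Phi^*)^2\Big)d\Phi .\tag{1.2}$$

The renormalised field is $\Phi^{\rm ren}=\Phi/(\mathbb E|\Phi_{oo}|^2)^{1/2}$, extended by zero outside $I_\Lambda\times I_\Lambda$. The construction problem is to choose $b=b_\Lambda$ so that $\Phi^{\rm ren}$ has a non-Gaussian limit.

### Previous results

Ordinary $\phi^4_4$ theory is trivial [8]. On Moyal space, Grosse and Wulkenhaar proved perturbative renormalisability [3]. Disertori, Gurau, Magnen and Rivasseau [4], working with the complex action above, proved that the beta function vanishes to all orders, and proposed the non-perturbative construction.

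The planar sector, which is the formal limit $\theta\to\infty$, obeys a closed non-linear equation. Grosse, Hock and Wulkenhaar solved it [1, 2]. Higher genera are accessible order by order: see [5] for complex fields, and [9] for a conjectural all-genus solution for real fields. These results do not produce a measure.

Non-perturbative constructions exist in two dimensions, by Wang [6] and by Song, Weber and Wulkenhaar [7]. The latter state the four-dimensional construction as a conjecture. To my knowledge it has been open for both real and complex fields, at every $\lambda>0$.

### Results

Let $\mathcal X$ be the Hilbert space of matrices with $\sum|a|^{-4}|c|^{-4}|\Phi_{ac}|^2<\infty$. The Moyal matrix basis embeds it continuously in $\mathcal S'(\mathbb R^4)$.

**Theorem 1.** *Let $0<\lambda\le1/\pi$, $m>0$ and $\alpha=\pi^{-1}\arcsin(\pi\lambda)$. Let $b_\Lambda=b_\Lambda(\lambda,m)$ be the counterterm defined in Section 4.1.*

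1. *As $\Lambda\to\infty$, the law of $\Phi^{\rm ren}$ under $\mu_{\Lambda,b_\Lambda}$ converges weakly on $\mathcal X$ to a probability measure $\nu_{\lambda,m}$. All moments of the entries converge, and they determine $\nu_{\lambda,m}$.*
2. *The limit is not Gaussian. With $G_{ac}=\int|\Phi_{ac}|^2d\nu_{\lambda,m}$, one has $\int|\Phi_{aa}|^4d\nu_{\lambda,m}<2G_{aa}^2$ for every $a$.*
3. *If $\lambda<1/\pi$, then $|a|^{1+\alpha}G_{aa}$ has a finite positive limit as $|a|\to\infty$.*
4. *Let $m\to\infty$ with $E_a/m\to x\ge0$ and $E_c/m\to y\ge0$. Then $G_{ac}$ converges to the planar two-point function $G(x,y)$ of [1, 2], with their mass parameter $\mu^2=2$.*

The parameter $m$ is proportional to $\theta$ times the squared renormalised mass, so part 4 is the limit $\theta\to\infty$.

The second theorem treats arbitrary spectra and shows that the range of $\lambda$ is optimal. Call an entire function *adapted* to a family $(E_a)$ if it vanishes at each point $x$ to order at least $\#\{a:E_a=x\}$. Let $\mathcal F$ be the Fock space of entire functions with

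$$\|F\|^2=\int|F|^2e^{-|z|^2}dA<\infty,\qquad dA=\pi^{-1}d^2z .$$

**Theorem 2.** *Let $(E_a)_{a\in I}$ be any countable family of real numbers. Let $I_\Lambda\uparrow I$ be finite sets containing a fixed index $o$, and consider (1.2).*

1. *For all $\Lambda$, $b$ and $k$, with $C$ depending only on $E_o$,*
$$\mathbb E|\Phi^{\rm ren}_{ac}|^{2k}\le k!\,\big(C(1+|E_a|)(1+|E_c|)\big)^k .$$
2. *If $\mathcal F$ contains a nonzero function adapted to $(E_a)_{a\in I}$, then some choice of $b_\Lambda$ gives a non-Gaussian limit. Otherwise, for every choice of $b_\Lambda$, the entries of $\Phi^{\rm ren}$ converge in law to independent standard complex Gaussians.*
3. *For the spectrum (1.1), a non-Gaussian limit exists if and only if $\lambda\le1/\pi$.*

These results concern the complex field at the self-dual point. I do not construct the real (Hermitian) model, which has the same planar two-point function. I make no claim about Borel summability or the Osterwalder–Schrader axioms.

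### Method and credit

We show that the law of $\Phi^{\rm ren}$ depends continuously on a single subspace of $\mathcal F$. The associated determinantal process is a Coulomb gas in a half-plane, repelled by charges at the points $E_a$. The function $R$ of [1] turns out to be the conformal map onto the region that the gas leaves empty. For the spectrum (1.1), that region becomes asymptotic to a wedge of opening $\pi(1-\alpha)$ as $\Lambda\to\infty$.

Several ingredients are known. The duality between Ginibre characteristic polynomials and complex matrix integrals appears in [10]. Products over eigenvalues obtained by Schur decomposition appear in [11, 12]. Bounding reproducing kernels by the maximum principle and $\bar\partial$-estimates is standard for random normal matrices [13].

## 2. Moment operators of a subspace

### 2.1 Determinantal processes

For a closed subspace $H\subset\mathcal F$, let $P$ be the orthogonal projection of $L^2(e^{-|z|^2}dA)$ onto $H$, and let $K$ be its reproducing kernel. With $k_w(z)=e^{z\bar w-|w|^2/2}$, put

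$$\rho(w)=K(w,w)e^{-|w|^2}=\|Pk_w\|^2=\sup_{F\in H,\ \|F\|\le1}|F(w)|^2e^{-|w|^2}\le1 .$$

Suppose all functions in $H$ vanish to order $d\ge1$ at $w$. The unitary map $F\mapsto F(w+z)e^{-\bar wz-|w|^2/2}$ moves $w$ to $0$. The power series of the Fock kernel and the Schwarz lemma then give, for $|z-w|\le1$,

$$\rho(z)\le|z-w|^{2d},\qquad \rho(z)\le e\,|z-w|^2\max_{|z'-w|=1}\rho(z').\tag{2.1}$$

We write $H_n\to H$ when the projections converge strongly. The kernels then converge pointwise.

Let $\mathbb E_H$ denote expectation for the determinantal point process $\{z_j\}$ of $P$ [14]. Its correlation functions with respect to $dA$ are $\rho_l=\det[K(z_i,z_j)]\prod_i e^{-|z_i|^2}$, and $\rho_l\le\prod_i\rho(z_i)$. If $\int|g|\rho\,dA<\infty$, then $PgP$ has trace norm at most $\int|g|\rho\,dA$, and

$$\mathbb E_H\prod_j(1+g(z_j))=\det(1+PgP),\qquad \operatorname{Tr}PgP=\int g\rho\,dA .\tag{2.2}$$

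In particular, for real $g\ge-1$,

$$\mathbb E_H\prod_j(1+g(z_j))\le\exp\int g\rho\,dA .\tag{2.3}$$

We also use $\|PgP\|_{HS}^2\le\int|g|^2\rho\,dA$. The regularised determinant $\det_2(1+B)=\det((1+B)e^{-B})$ is continuous in the Hilbert–Schmidt norm.

### 2.2 Transfer operators

Fix a finite index set $I_0$. Let $\mathcal P_k$ be the space of homogeneous holomorphic polynomials of degree $k$ in $(Y_{ac})_{a,c\in I_0}$. Give it the inner product $\langle f_1,f_2\rangle=\int f_1\bar f_2\,d\gamma$, where $\gamma$ is the standard complex Gaussian measure. The adjoint of multiplication by $Y_{ac}$ is $\partial_{ac}=\partial/\partial Y_{ac}$.

On $\mathcal P_k$ define

$$T_z=\sum_{\substack{J,J'\subset I_0\\|J|=|J'|}}\frac{\det(Y_{ac})_{a\in J,c\in J'}\ \det(\partial_{ac})_{a\in J,c\in J'}}{\prod_{a\in J}(E_a-z)\prod_{c\in J'}(E_c-\bar z)} .$$

The empty term is the identity. Enlarging $I_0$ does not change the action on polynomials in the old variables. With $h(z)=(1+|z|^2)^{-1}$, Euler's identity gives

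$$T_z=(1+kh(z))\,\mathrm{Id}+O(|z|^{-3})\qquad(z\to\infty).\tag{2.4}$$

Only the scalar term in (2.4) fails to be integrable at infinity, which is why one wave-function renormalisation suffices. Products of the $T_{z_j}$ are ordered by increasing $|z_j|$.

**Proposition 3.** *Suppose all functions in $H$ are adapted to $(E_a)_{a\in I_0}$. Then the limit*

$$\mathbf T_k(H)=\lim_{r\to\infty}\mathbb E_HM_r,\qquad M_r=e^{-k\int_{|z|<r}h\rho\,dA}\prod_{|z_j|<r}T_{z_j},$$

*exists uniformly in $H$, and it depends continuously on $H$.*

*Proof.* Near a point $x$ of multiplicity $d$ we have $\|T_z\|\le C|z-x|^{-2d}$ and $\rho(z)\le|z-x|^{2d}$. Hence $\|T_z-1\|\rho(z)\le C$ everywhere. For fixed $r$,

$$\mathbb E_H\prod_{|z_j|<r}T_{z_j}=\sum_{l\ge0}\int_{|z_1|<\dots<|z_l|<r}(T_{z_1}-1)\cdots(T_{z_l}-1)\,\rho_l\,dA^{\otimes l}.$$

So $\mathbb E_HM_r$ is continuous in $H$ by dominated convergence. It remains to show that it is uniformly Cauchy in $r$.

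Take $p=1+1/(2|I_0|)$. By (2.3),

$$\mathbb E_H\|M_r\|^p\le\exp\int_{|z|<r}\big(\|T_z\|^p-1-pkh\big)\rho\,dA\le C .$$

Indeed, the singularities of the integrand are at most $C|z-x|^{-1}$, and it is $O(|z|^{-3})$ at infinity.

For large $r$ and $r'>r$, write $M_{r'}=M_rW$. Let

$$\xi=\sum h(z_j)-\int h\rho\,dA,\qquad \xi'=\sum|z_j|^{-3},$$

with sums and integral over $r\le|z|<r'$. By (2.4), $\|W-1\|\le e^{k|\xi|+C\xi'}-1$. By (2.3), for each real $s$,

$$\mathbb E_He^{s\xi}\le e^{C_s/r^2},\qquad \mathbb E_He^{s\xi'}\le e^{C_s/r}.$$

Thus $\xi$ and $\xi'$ tend to zero in probability and have bounded exponential moments, uniformly in $H$ and $r'$. So $W\to1$ uniformly in every $L^q$ with $q<\infty$. Hölder's inequality finishes the proof. ∎

### 2.3 Single entries

Put $g_{ac}(z)=(E_a-z)^{-1}(E_c-\bar z)^{-1}$. Then $T_zY_{ac}^k=(1+kg_{ac}(z))Y_{ac}^k$. By (2.2), $Y_{ac}^k$ is an eigenvector of $\mathbf T_k(H)$ with eigenvalue

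$$\tau_k(a,c)=\exp\Big(k\int(g_{ac}-h)\rho\,dA\Big)\,{\det}_2(1+kPg_{ac}P).\tag{2.5}$$

Here $Pg_{ac}P$ is Hilbert–Schmidt, because $g_{ac}\rho$ is locally integrable and $g_{ac}$ is square integrable at infinity.

Two bounds hold uniformly in $H$. First, Jensen's inequality gives

$$\tau_1(o,o)\ge\exp\Big(-\int|\log(1+g_{oo})-h|\,dA\Big)>0.\tag{2.6}$$

Second, use $\rho\le\min(1,|z-E_a|^2)$ and split the integral at $|z-E_a|=3(1+|E_a|)$. This gives $\int(g_{aa}-h)\rho\,dA\le2\log(1+|E_a|)+C$. Since $|g_{ac}|\le\frac12(g_{aa}+g_{cc})$, inequality (2.3) yields

$$|\tau_k(a,c)|\le\big(C(1+|E_a|)(1+|E_c|)\big)^k.\tag{2.7}$$

## 3. The moment formula

### 3.1 The subspace attached to the measure

The Bargmann transform

$$u\mapsto(2\pi)^{-1/4}\int u(t)\,e^{tz-t^2/4-z^2/2}dt$$

is unitary from $L^2(\mathbb R)$ onto $\mathcal F$. Let $\mathcal F_b$ be the image of $L^2(-\infty,2b)$. Its density is $\rho(z)=\mathbb P(\mathcal N<2b-2\operatorname{Re}z)$, where $\mathcal N$ is a standard real Gaussian. Hence

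$$|F|^2\le\|F\|^2e^{q_b}\quad(F\in\mathcal F_b),\qquad q_b(z)=|z|^2-2(\operatorname{Re}z-b)_+^2.\tag{3.1}$$

Conversely,

$$F\in\mathcal F,\quad\int|F|^2e^{-q_b}dA<\infty\quad\Longrightarrow\quad F\in\mathcal F_b.\tag{3.2}$$

Indeed, on $\operatorname{Re}z>b$ the integrand is a constant times $|Fe^{z^2/2-2bz}|^2$. By the mean value inequality this is bounded on $\operatorname{Re}z\ge b+1$. The Paley–Wiener theorem then shows that $u(t)e^{-t^2/4}$ vanishes for $t>2b$.

Let $H_{\Lambda,b}$ be the space of functions in $\mathcal F_b$ adapted to $(E_a)_{a\in I_\Lambda}$.

**Theorem 4.** *Under $\mu_{\Lambda,b}$, for $f_1,f_2\in\mathcal P_k$ and with $H=H_{\Lambda,b}$,*

$$\mathbb E\big[f_1(\Phi^{\rm ren})\overline{f_2(\Phi^{\rm ren})}\big]=\tau_1(o,o)^{-k}\,\langle\mathbf T_k(H)f_1,f_2\rangle.\tag{3.3}$$

Moments with unequal degrees vanish by phase invariance, so (3.3) gives all moments.

*Proof.* Take $I_0=I_\Lambda$ and $N=|I_\Lambda|$. Put $E=\operatorname{diag}(E_a)$, $x_n=b-\sqrt n$ and $\tilde E=E-x_n$, which is positive for large $n$. Consider the probability measures

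$$\mu^{(n)}(dY)\propto W(Y)^n\gamma(dY),\qquad W(Y)=\det\begin{pmatrix}\tilde E&-Y\\Y^*&\tilde E\end{pmatrix}.$$

**Step 1: an operator identity.** Introduce Grassmann variables $\psi_{ja},\bar\psi_{ja},\chi_{ja},\bar\chi_{ja}$ for $1\le j\le n$ and $a\in I_\Lambda$. Normalise the Berezin integral by $\int e^{\bar\Psi B\Psi}=\det B$. For an $n\times n$ matrix $X$, set

$$u_j=-\sum_{a,c}\bar\psi_{ja}\chi_{jc}Y_{ac},\qquad v_j=\sum_{a,c}\bar\chi_{jc}\psi_{ja}\partial_{ac},$$

$$w(X)=\bar\psi(E\otimes1-1\otimes X)\psi+\bar\chi(E\otimes1-1\otimes X^*)\chi,$$

$$\mathcal D(X)=\int e^{w(X)}e^{\sum u_j}e^{\sum v_j}.$$

Thus $\mathcal D(X)$ is obtained from

$$\det\begin{pmatrix}E\otimes1-1\otimes X&-Y\otimes1\\Y^*\otimes1&E\otimes1-1\otimes X^*\end{pmatrix}$$

by replacing $\bar Y_{ac}$ with $\partial_{ac}$, all derivatives standing on the right. In particular it is invariant under unitary conjugation of $X$.

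The commutator $[v_i,u_j]=(\bar\psi_j\cdot\psi_i)(\bar\chi_i\cdot\chi_j)$ is central, so $e^{v_i}e^{u_j}=e^{[v_i,u_j]}e^{u_j}e^{v_i}$. On the other hand, adding a standard complex Gaussian $\xi$ to $X_{ji}$ and averaging multiplies $e^{w(X)}$ by

$$\mathbb E\,e^{-\xi\,\bar\psi_j\cdot\psi_i-\bar\xi\,\bar\chi_i\cdot\chi_j}=e^{[v_i,u_j]}.$$

So averaging the entry $(j,i)$ moves $e^{v_i}$ to the left of $e^{u_j}$.

Let $X-x_n$ have independent standard complex Gaussian entries. We compute $\mathbb E\mathcal D(X)$ in two ways.

First, averaging all entries moves all derivatives to the left. Taking adjoints of the derivatives gives

$$\langle\mathbb E\mathcal D(X)f_1,f_2\rangle=\int f_1\bar f_2\,W^n\,d\gamma .$$

Second, use the Schur decomposition of the Ginibre ensemble [14, §6.3]. The matrix $X$ is unitarily conjugate to a lower triangular matrix whose diagonal $z_1,\dots,z_n$ is ordered by modulus. The entries below the diagonal are independent standard Gaussians, independent of the $z_j$. The $z_j$ have density proportional to $\prod_{i<j}|z_i-z_j|^2\prod_je^{-|z_j-x_n|^2}$. Averaging only the entries below the diagonal gives

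$$\int e^{w(\operatorname{diag}z)}\prod_{j=1}^n\big(e^{u_j}e^{v_j}\big)=\prod_{j=1}^n\Big(\prod_a|E_a-z_j|^2\Big)T_{z_j},$$

where each factor is evaluated by the Cauchy–Binet formula.

Weighting the eigenvalue density by $\prod_{j,a}|E_a-z_j|^2$ produces the determinantal process of

$$H^{(n)}=\{e^{x_nz}p(z):\ p\text{ an adapted polynomial},\ \deg p<n+N\}.$$

Therefore $\int f_1\bar f_2\,d\mu^{(n)}=\mathbb E_{H^{(n)}}\langle\prod_jT_{z_j}f_1,f_2\rangle$. This is (3.3) for $\mu^{(n)}$ and $H^{(n)}$, since the factor $e^{k\int h\rho\,dA}$ cancels on normalising the field.

**Step 2: the measures converge.** Substitute $Y=n^{-1/4}\tilde E^{1/2}\Phi\tilde E^{1/2}$, so that $Y_{ac}=n^{1/4}(1+o(1))\Phi_{ac}$. The density of $\Phi$ is proportional to

$$\exp\Big(-\sum_{a,c}\big(E_a+E_c-2b+O(n^{-1/2})\big)|\Phi_{ac}|^2-\operatorname{Tr}V_n(\Phi\Phi^*)\Big),\qquad V_n(x)=\int_0^x\frac{s\,ds}{1+s/\sqrt n}.$$

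The $V_n$ increase to $x^2/2$, and $V_n(x)\sim\sqrt n\,x$ as $x\to\infty$. For large $n$ these densities therefore have a common Gaussian majorant. So all moments converge to those of (1.2).

**Step 3: the subspaces converge.** The space $\{e^{x_nz}p:\deg p<n+N\}$ has density $\mathbb P(\mathrm{Poisson}(|z-x_n|^2)<n+N)$. By the central limit theorem this tends to the density of $\mathcal F_b$. Reproducing kernels are locally bounded and determined by their diagonal values, so the kernels converge. The projections thus converge weakly to a projection, hence strongly.

Imposing the $N$ vanishing conditions subtracts a projection of rank $N$. These conditions are linearly independent on $\mathcal F_b$, because the functions $t^je^{tx}$ are linearly independent on a half-line. So the subtracted projections converge too, and $H^{(n)}\to H_{\Lambda,b}$. Proposition 3 completes the proof. ∎

### 3.2 Consequences

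Since $\|Y_{ac}^k\|^2=k!$, we obtain

$$\mathbb E|\Phi^{\rm ren}_{ac}|^{2k}=k!\,\tau_k(a,c)/\tau_1(o,o)^k.\tag{3.4}$$

Together with (2.6) and (2.7), this proves Theorem 2(1).

**Corollary 5.** *Suppose $H_{\Lambda,b_\Lambda}\to H$. Then the entries of $\Phi^{\rm ren}$ converge jointly in law and with all moments. The limit is determined by (3.3), and it is Gaussian if and only if $H=0$. For the spectrum (1.1), the laws converge weakly on $\mathcal X$.*

*Proof.* The moments converge by Proposition 3. The bound in Theorem 2(1) makes the moment problem determinate. For (1.1) it also bounds $\mathbb E\sum(|a||c|)^{-7/2}|\Phi^{\rm ren}_{ac}|^2$, which gives tightness in $\mathcal X$.

If $H=0$, then $\mathbf T_k=\mathrm{Id}$ and the entries are independent standard Gaussians. If $H\ne0$, then $Pg_{aa}P$ is a nonzero positive operator. In terms of its eigenvalues $s_i$, formula (2.5) gives

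$$\frac{\mathbb E|\Phi_{aa}|^4}{2(\mathbb E|\Phi_{aa}|^2)^2}=\prod_i\frac{1+2s_i}{(1+s_i)^2}<1.\tag{3.5}$$

This ratio equals $1$ for a phase-invariant Gaussian. ∎

*Proof of Theorem 2(2).* Let $H^*_\Lambda$ consist of all functions in $\mathcal F$ adapted to $(E_a)_{a\in I_\Lambda}$. These spaces decrease to a space $H^*$. If $H^*=0$, then the subspaces $H_{\Lambda,b_\Lambda}\subset H^*_\Lambda$ tend to $0$ for every choice of $b_\Lambda$.

Suppose $H^*\neq0$. As in Step 3, $H_{\Lambda,b}\to H^*_\Lambda$ when $b\to\infty$. A diagonal choice of $b_\Lambda$ gives $H_{\Lambda,b_\Lambda}\to H^*$. In both cases Corollary 5 applies. ∎

*Proof of necessity in Theorem 2(3).* Let $0\ne F\in\mathcal F$ be adapted to (1.1). On the right half-plane, $f(w)=F(\sqrt w)$ satisfies $\log|f(w)|\le|w|/2+C$. It has a zero of order at least $k$ at $k^2/\lambda$. Carleman's formula [15, §3.7] for its zeros $r_je^{i\vartheta_j}$ reads

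$$\sum_{1<r_j<T}\Big(\frac1{r_j}-\frac{r_j}{T^2}\Big)\cos\vartheta_j=\frac1{\pi T}\int_{-\pi/2}^{\pi/2}\log|f(Te^{i\vartheta})|\cos\vartheta\,d\vartheta+\frac1{2\pi}\int_1^T\Big(\frac1{y^2}-\frac1{T^2}\Big)\log|f(iy)f(-iy)|\,dy+O(1).$$

The left side is at least $\frac\lambda2\log T-C$. The right side is at most $\frac1{2\pi}\log T+C$. Hence $\lambda\le1/\pi$. ∎

Sufficiency follows from Theorem 1, to which we now turn.

## 4. A subharmonic weight from the planar solution

From now on $E_a$ is given by (1.1), $0<\lambda\le1/\pi$ and $m>0$.

### 4.1 The conformal map and the counterterm

Let $\eta(t)=(t-1)/(t+1)$ and $1<\ell<\infty$. By Hilbert's inequality, the operator with kernel $\lambda\eta(t)/(t+\zeta)$ has norm at most $\pi\lambda\eta(\ell)<1$ on $L^2(1,\ell)$. The Neumann series therefore gives a unique constant $\beta_\ell>0$ and a function $r_\ell$, positive on $[0,\infty)$, with

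$$r_\ell(\zeta)=\beta_\ell+\lambda\int_1^\ell\frac{\eta(t)r_\ell(t)}{t+\zeta}dt,\qquad r_\ell(1)=m.\tag{4.1}$$

Then $R_\ell(\zeta)=(\zeta-1)r_\ell(\zeta)$ satisfies

$$R_\ell(\zeta)=\beta_\ell\zeta+b(\ell)-\lambda\int_1^\ell\frac{R_\ell(t)}{t+\zeta}dt,\qquad b(\ell)=-\beta_\ell+\lambda\int_1^\ell\frac{R_\ell(t)}{t+1}dt.\tag{4.2}$$

This is the function $R$ of [1] for a linear spectral density.

Put $f_\ell=1_{[1,\ell]}\,r_\ell/(t+1)$. Subtracting the value at $\zeta=1$ in (4.1) gives

$$r_\ell(\zeta)=m-\lambda(\zeta-1)\int\frac{\eta(t)f_\ell(t)}{t+\zeta}dt.\tag{4.3}$$

Hence $f_\ell=(1+\lambda\mathcal A_\ell)^{-1}\big(m1_{[1,\ell]}/(t+1)\big)$, where $\mathcal A_\ell$ has kernel $\eta(s)\eta(t)/(s+t)$ on $[1,\ell]^2$. The $\mathcal A_\ell$ are positive semidefinite, uniformly bounded and strongly continuous in $\ell\in(1,\infty]$. So $f_\ell$ is continuous in $L^2$, and $R_\ell\to R_\infty$ locally uniformly off $(-\infty,-1]$.

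For $\ell=\infty$, (4.3) is the Fredholm equation solved in [2]. Its solution is

$$R_\infty(\zeta)=m(\zeta-1)\,{}_2F_1\big(\alpha,1-\alpha;2;\tfrac{1-\zeta}2\big).\tag{4.4}$$

In particular $R_\infty(t)\to\infty$ as $t\to\infty$. Each $R_\ell$ increases on $[0,\infty)$, and $R_\ell(\ell)\le m(\ell-1)$. So the continuous function $\ell\mapsto R_\ell(\ell)$ takes every positive value.

**Definition of the counterterm.** Put

$$u_\Lambda=\sqrt{\Lambda(\Lambda+1)+1/6},\qquad L_\Lambda=\kappa u_\Lambda.$$

Let $\ell(\Lambda)$ be the least $\ell$ with $R_\ell(\ell)=L_\Lambda$, and set $b_\Lambda=b(\ell(\Lambda))$.

Note that $\ell(\Lambda)\to\infty$. Below we index objects by $\Lambda$, and drop the index when it is fixed.

We record the geometry of $R$. For $\operatorname{Re}\zeta\ge0$, (4.1) and (4.2) give

$$\operatorname{Re}R(\zeta)\ge R(0)\ge-2m,\qquad |R(\zeta)|\ge R(|\zeta|)/\sqrt2\quad(|\zeta|\ge1).\tag{4.5}$$

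The last inequality holds because all terms in (4.1) lie in one quadrant.

By (4.2), $\operatorname{Im}R(\zeta)$ has the sign of $\operatorname{Im}\zeta$, and $\operatorname{Re}R(is)$ increases strictly with $|s|$ towards $b$. Thus $R$ is injective on $i\mathbb R\cup\{\infty\}$. By the argument principle it maps $\{\operatorname{Re}\zeta>0\}$ conformally onto a domain $\Omega$ bounded by $R(i\mathbb R)$. The same holds for $R_\infty$, by Hurwitz's theorem and (4.5).

Put $S=\mathbb C\setminus\Omega$. Then $[0,\infty)\subset\Omega$ and $\{\operatorname{Re}z<-2m\}\subset S$.

### 4.2 The potential

Define

$$\Sigma(z)=\bar z\ \text{ on }S,\qquad \Sigma(z)=R(-R^{-1}(z))\ \text{ on }\Omega\setminus[0,L].$$

This function is continuous across $\partial\Omega$, since $R(-is)=\overline{R(is)}$. It satisfies $\Sigma(\bar z)=\overline{\Sigma(z)}$. By (4.2), $\operatorname{Im}\Sigma(x+i0)=-\pi\lambda x$ on $(0,L)$, and the singularity at $L$ is logarithmic.

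Consequently the form $2\operatorname{Re}(\Sigma\,dz)$ has a continuous primitive $Q$ on $\mathbb C$ that equals $|z|^2$ on $S$. It satisfies

$$\partial\bar\partial Q=1_S+\pi\varsigma,\qquad \varsigma=\lambda x\,1_{[0,L]}(x)\,dx.\tag{4.6}$$

Put $U=|z|^2-Q$, $\varepsilon_0=\lambda/60$ and $\Gamma=\{z:\operatorname{dist}(z,[0,L])\le\varepsilon_0|z|\}$. We use the same definitions for $\Lambda=\infty$, with $L=\infty$.

**Lemma 6.**

1. *For finite $\Lambda$, $U\ge0$ and $Q-q_b$ is bounded.*
2. *$U\ge\frac12\lambda\varepsilon_0|z|^2$ on $\Gamma$. In particular $\Gamma\subset\Omega$.*
3. *$Q_\Lambda\to Q_\infty$ locally uniformly, and $U_\infty>0$ on $\Omega_\infty$. Each compact subset of $\operatorname{int}S_\infty$ lies in $S_\Lambda$ for large $\Lambda$.*

*Proof.* (1) By (4.2),

$$R(\zeta)+R(-\zeta)=2b-2\lambda\int_1^\ell\frac{tR(t)}{t^2-\zeta^2}dt .$$

Hence $\Sigma(z)=2b-z+O(|z|^{-2})$ at infinity in $\Omega$, and there $U=2(\operatorname{Re}z-b)^2+\text{const}+o(1)$. Along $\partial\Omega$ we have $U=0$ and $\operatorname{Re}z\to b$, so the constant is zero. Since $S\subset\{\operatorname{Re}z\le b\}$, the difference $Q-q_b$ is bounded.

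For $z=x+iy=R(\zeta)\in\Omega$ with $y>0$,

$$\partial_yU=2\operatorname{Im}\big(R(\zeta)+R(-\zeta)\big)=-4\lambda\int_1^\ell\frac{tR(t)\operatorname{Im}\zeta^2}{|t^2-\zeta^2|^2}dt<0.\tag{4.7}$$

Moving upwards from $z$, the function $U$ decreases. It either reaches the value $0$ on $\partial\Omega$ or tends to $2(x-b)^2$. By symmetry and continuity, $U\ge0$ everywhere.

(2) Green's formula on a disc, (4.6) and $U\ge0$ give

$$U(z)\ge2\int_{|x-z|<r}\log\frac r{|x-z|}\,d\varsigma(x)-r^2 .$$

For $0\ne z\in\Gamma$, the segment $[0,L]$ contains an interval of length $\varepsilon_0|z|$ lying within distance $2\varepsilon_0|z|$ of $z$. Its $\varsigma$-mass is at least $\frac12\lambda\varepsilon_0|z|^2$. Taking $r=2e\varepsilon_0|z|$ gives $U(z)\ge(\lambda\varepsilon_0-30\varepsilon_0^2)|z|^2$. The case $\Lambda=\infty$ follows from (3).

(3) By (4.5), preimages of bounded sets under $R_\ell$ are bounded uniformly for large $\ell$. Together with $R_\ell\to R_\infty$, this proves the last assertion. With Hurwitz's theorem it also gives $\Sigma_\Lambda\to\Sigma_\infty$ almost everywhere.

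The densities $\eta f_\ell$ in (4.3) vanish at $1$ and are bounded in $L^2$. For large $\ell$ they are uniformly Lipschitz on any given compact interval. Their Cauchy integrals are therefore locally uniformly bounded up to the cut, and so are the $\Sigma_\Lambda$. Thus the gradients of the $Q_\Lambda$ converge almost everywhere and locally boundedly. Since the $Q_\Lambda$ agree on $\{\operatorname{Re}z<-2m\}$, they converge locally uniformly.

By Fatou's lemma, the strict inequality (4.7) persists in the limit. As $U_\infty\ge0$, this forces $U_\infty>0$ on $\Omega_\infty$. ∎

### 4.3 Restoring the discrete spectrum

For $\Lambda\ge0$ define

$$D_\Lambda(z)=\sum_{k=1}^\Lambda k\log|z-\kappa k|^2+\frac1{12}\log(1+|z|^2)-\int_0^{L_\Lambda}\lambda x\log|z-x|^2dx .$$

Our choice of $L_\Lambda$ makes the total charge zero.

**Lemma 7.** *With $C$ depending only on $\lambda$, we have $|D_\Lambda|\le C$ off $\Gamma_\Lambda$, and $D_\Lambda\le C(1+|z|)$ everywhere. Moreover $D_\Lambda-D_{\Lambda'}\to0$ locally uniformly as $\Lambda,\Lambda'\to\infty$.*

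*Proof.* Let $B_j$ be the periodic Bernoulli functions. The signed measure $\sum_kk\delta_k+\frac1{12}\delta_0-u\,du$ on $[0,\infty)$ has the distribution function $\sigma_1$ and successive primitives $\sigma_2,\sigma_3$ given by

$$\sigma_1=-uB_1+\tfrac12B_2,\qquad\sigma_2=-\tfrac12uB_2+\tfrac13B_3,\qquad\sigma_3=-\tfrac16uB_3+\tfrac18B_4 .$$

We have $\sigma_1(u_\Lambda)=0$ for every $\Lambda\geq0$. With $f(u)=\log|z-\kappa u|^2$ and $\Lambda'<\Lambda$, integration by parts gives

$$D_\Lambda-D_{\Lambda'}=\big[-\sigma_2f'+\sigma_3f''\big]_{u_{\Lambda'}}^{u_\Lambda}-\int_{u_{\Lambda'}}^{u_\Lambda}\sigma_3f'''\,du.\tag{4.8}$$

Here $|\sigma_j|\le Cu$ and $|f^{(j)}|\le C|z-\kappa u|^{-j}$. Also, $D_0$ is bounded on $\mathbb C$.

Off $\Gamma_\Lambda$ we have $|z-\kappa u|\ge u/C$. So (4.8) with $\Lambda'=0$ proves the first claim.

Since $u_\Lambda=\Lambda+\frac12+o(1)$, the term $(\sigma_2f')(u_\Lambda)$ converges to $-B_2(\frac12)$, locally uniformly in $z$. The other terms in (4.8) tend to zero. This proves the last claim.

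Finally, (4.8) is bounded when $|z|\le L_{\Lambda'}/2$. For the second claim we may therefore assume $L_\Lambda\le C(1+|z|)$. If $|\operatorname{Im}z|\ge1$, then (4.8) gives $|D_\Lambda|\le CL_\Lambda$. If $|\operatorname{Im}z|<1$, replace $z$ by $\operatorname{Re}z+i$. This increases the first two terms of $D_\Lambda$ and changes the integral by at most $2\pi\lambda L_\Lambda$. ∎

Our weight is $\varphi_\Lambda=Q_\Lambda+D_\Lambda$. Since $\partial S_\Lambda$ has zero area,

$$\partial\bar\partial\varphi_\Lambda=w_\Lambda+\pi\sum_{k\le\Lambda}k\,\delta_{\kappa k},\qquad w_\Lambda=1_{\operatorname{int}S_\Lambda}+\tfrac1{12}(1+|z|^2)^{-2}.\tag{4.9}$$

Lemmas 6 and 7 give, with $C$ depending only on $\lambda$,

$$\varphi_\Lambda\le|z|^2-\tfrac12U_\Lambda+C\ \text{ on }\mathbb C,\qquad\varphi_\Lambda\ge|z|^2-C\ \text{ on }S_\Lambda.\tag{4.10}$$

For fixed $\Lambda$, the difference $\varphi_\Lambda-q_{b_\Lambda}$ is bounded above on $\mathbb C$, and it is bounded outside the compact set $\Gamma_\Lambda$. There is also a function $\varphi_\infty$ such that $\varphi_\Lambda-\varphi_\infty\to0$ locally uniformly, the logarithmic singularities cancelling.

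## 5. Removing the cutoff

Write $H_\Lambda=H_{\Lambda,b_\Lambda}$. Distances are taken in $L^2(e^{-|z|^2}dA)$.

We use Hörmander's theorem in the following form [16]. Let $\varphi$ be subharmonic on $\mathbb C$ with $\partial\bar\partial\varphi\ge w$, where $w>0$ is lower semicontinuous. Then $\bar\partial u=f$ has a solution with $\int|u|^2e^{-\varphi}\le\int|f|^2e^{-\varphi}/w$, whenever the right side is finite.

**Lemma 8.** *The following hold with $C$ depending only on $\lambda$.*

1. *Every $F\in H_\Lambda$ satisfies $|F|^2\le C(1+m)\|F\|^2e^{\varphi_\Lambda}$.*
2. *If $\Psi\in C_c^\infty(\mathbb C)$ and $\int|\Psi|^2e^{-\varphi_\Lambda}dA<\infty$, then*
$$\operatorname{dist}(\Psi,H_\Lambda)^2\le C\int|\bar\partial\Psi|^2\,\frac{e^{-\varphi_\Lambda}}{w_\Lambda}\,dA .$$

*Proof.* (1) Let $\|F\|=1$. On $S$ the claim follows from $|F|^2\le e^{|z|^2}$ and (4.10). On $\overline\Omega$, the function

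$$\omega=\frac1{12}\log\frac{1+|z|^2}{|z+2m+1|^2}$$

satisfies $|\omega|\le\frac16\log(2m+3)$, by (4.5). Since $F$ is adapted, (4.9) shows that $\log|F|^2-\varphi_\Lambda+\omega$ is subharmonic in $\Omega$. It is bounded above by (3.1), and it is at most $C+\sup|\omega|$ on $\partial\Omega$. The maximum principle for subharmonic functions that are bounded above gives the claim.

(2) Solve $\bar\partial u=\bar\partial\Psi$ by Hörmander's theorem. Then $F=\Psi-u$ is entire and $\int|F|^2e^{-\varphi_\Lambda}dA<\infty$. The singularity $|z-\kappa k|^{-2k}$ of the weight forces a zero of order at least $k$ at $\kappa k$, for each $k\le\Lambda$. By (3.2), $F\in\mathcal F_{b_\Lambda}$. Thus $F\in H_\Lambda$. Finally $\|u\|^2\le C\int|u|^2e^{-\varphi_\Lambda}dA$ by (4.10). ∎

**Proposition 9.** *The spaces $H_\Lambda$ converge to*

$$H_\infty=\{F\in\mathcal F:\ |F|^2\le C_Fe^{\varphi_\infty}\text{ for some constant }C_F\}.$$

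*With $d(z)=\operatorname{dist}(z,\Omega_\infty)$ and $C$ depending only on $\lambda$, the density of $H_\infty$ satisfies*

$$\rho\le C(1+m)e^{-U_\infty/2},\qquad 1-\rho\le Ce^{-d^2/16}.\tag{5.1}$$

*Proof.* By Lemma 8(1), every weak limit point of a bounded sequence $F_\Lambda\in H_\Lambda$ lies in $H_\infty$. We show conversely that $\operatorname{dist}(F,H_\Lambda)\to0$ for each $F\in H_\infty$.

Choose a smooth function $\chi$ on $\mathbb C$ with $\chi(z)=(1+z)^{-3}$ for $|1+z|\ge\frac12$. Choose a smooth $\chi_0$ with values in $[0,1]$, equal to $1$ for $|z|\le1$ and to $0$ for $|z|\ge2$. For $\delta<1/(4m)$ and $r>2/\delta$, put

$$\Psi(z)=\chi(\delta z)\,\chi_0(z/r)\,F(z).$$

Then $\bar\partial\Psi$ is supported in two regions.

* The disc $|z+1/\delta|\le1/(2\delta)$ lies in $\operatorname{int}S_\Lambda$. There $w_\Lambda\ge1$ and $e^{-\varphi_\Lambda}\le Ce^{-|z|^2}$. Its contribution in Lemma 8(2) is at most $C\delta^2\|F\|^2$.
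* On the annulus $r\le|z|\le2r$ we have $w_\Lambda\ge r^{-4}/C$ for large $r$, and $|F|^2e^{-\varphi_\Lambda}\le2C_F$ for large $\Lambda$. Its contribution is at most $CC_F\,r^{-2}(\delta r)^{-6}r^4r^2$.

Therefore

$$\limsup_{\Lambda\to\infty}\operatorname{dist}(F,H_\Lambda)\le\|F-\Psi\|+C\delta\|F\|+CC_F^{1/2}\delta^{-3}r^{-1}.$$

Let $r\to\infty$ and then $\delta\to0$. The right side tends to zero, the first term by dominated convergence.

Let $P_\Lambda$ be the projection onto $H_\Lambda$. We have shown that $P_\Lambda F\to F$ on $H_\infty$, hence on its closure. By the first sentence of the proof, $H_\infty$ is closed. If $F\perp H_\infty$, then all weak limit points of $P_\Lambda F$ lie in $H_\infty$, so $\|P_\Lambda F\|^2=\langle P_\Lambda F,F\rangle\to0$. Thus $H_\Lambda\to H_\infty$.

The first bound in (5.1) follows from Lemma 8(1) and (4.10). For the second we may assume $d=d(z_0)\ge1$. Apply Lemma 8(2) to $\Psi=\chi_0(4(z-z_0)/d)\,k_{z_0}$, whose support lies in $\operatorname{int}S_\Lambda$ for large $\Lambda$. Since $|k_{z_0}|^2e^{-|z|^2}=e^{-|z-z_0|^2}$, both $\|k_{z_0}-\Psi\|^2$ and $\operatorname{dist}(\Psi,H_\Lambda)^2$ are at most $Ce^{-d^2/16}$. Now use $1-\rho(z_0)=\operatorname{dist}(k_{z_0},H_\infty)^2$. ∎

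Since $S_\infty$ contains a half-plane, (5.1) shows that $H_\infty\ne0$. Corollary 5 and (3.5) now prove **parts 1 and 2 of Theorem 1**, and complete the proof of Theorem 2. All moments of $\nu_{\lambda,m}$ are given by (3.3) with $H=H_\infty$.

## 6. The two-point function

We drop the index $\infty$. By (3.4), $G_{ac}=\tau_1(a,c)/\tau_1(o,o)$.

### 6.1 Proof of Theorem 1(3)

Fix $m$ and assume $\alpha<\frac12$. The connection formula for ${}_2F_1$ at infinity turns (4.4) into

$$R(\zeta)=C_0\,\zeta^{1-\alpha}\big(1+O(|\zeta|^{2\alpha-1})\big),\qquad C_0>0,$$

uniformly in the cut plane. Put

$$\vartheta=\frac{\pi(1-\alpha)}2,\qquad \varepsilon=\frac{1-2\alpha}{1-\alpha},\qquad S_0=\{|\arg z|\ge\vartheta\}.$$

At infinity, $\partial\Omega$ lies within $O(|z|^{1-\varepsilon})$ of $\partial S_0$. In the upper half of $\Omega$ we have $\Sigma(z)=e^{-2i\vartheta}z+O(|z|^{1-\varepsilon})$.

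Compare $U$ with $U_0=2\operatorname{dist}(z,S_0)^2$. In the sector $0<\arg z<\vartheta$ one has $\partial U_0=\bar z-e^{-2i\vartheta}z$. Hence $\nabla(U-U_0)=O(|z|^{1-\varepsilon})$, and $U=U_0+O(|z|^{2-\varepsilon})$.

By (5.1), $|\rho-1_{S_0}|$ decays faster than any power of $|z|$ at points whose distance from $\partial S_0$ exceeds $C|z|^{1-\varepsilon/2}$. It follows that

$$\int_{|z|<r}|\rho-1_{S_0}|\,dA=O(r^{2-\varepsilon/2}),\qquad\text{and so}\qquad\int h\,|\rho-1_{S_0}|\,dA<\infty.\tag{6.1}$$

Let $x=E_a\to\infty$, and let $B\subset\Gamma$ be the disc with centre $x$ and radius $\varepsilon_0x/2$. Lemma 6(2), (5.1) and (2.1) give $\int_Bg_{aa}\rho\,dA\to0$. Off $B$ we have $g_{aa}\le C(x+|z|)^{-2}\le Ch$. Using the trace norm on $B$ and the Hilbert–Schmidt norm off $B$, we get $\|Pg_{aa}P\|_{HS}\to0$.

The determinant in (2.5) therefore tends to $1$. By (6.1) and dominated convergence,

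$$\log\tau_1(a,a)=\int_{S_0}\big(|x-z|^{-2}-h\big)dA-\int h\,(\rho-1_{S_0})\,dA+o(1).$$

The sector $S_0$ fills the fraction $(1+\alpha)/2$ of each circle about the origin. Rescaling $z$ by $x$ shows that the first integral equals $-(1+\alpha)\log x$ plus a constant. ∎

### 6.2 Proof of Theorem 1(4)

A superscript $1$ denotes the objects for $m=1$. By scaling, $S=mS^1$ and $U(z)=m^2U^1(z/m)$. So (5.1) and Lemma 6(3) give $\rho(mz)\to1_{S^1}(z)$ almost everywhere.

Choose a compact neighbourhood $B\subset\Omega^1$ of $\{0,x,y\}$. On $mB$ we have $\rho\le Cme^{-m^2/C}$. By (2.1), the integrals of $|g_{ac}|\rho$ and $g_{oo}\rho$ over $mB$ tend to zero. Off $mB$,

$$|g_{ac}|+g_{oo}\le C(m+|z|)^{-2},\qquad |g_{ac}-g_{oo}|\le Cm(m+|z|)^{-3}.$$

The determinants in (2.5) for $(a,c)$ and for $(o,o)$ therefore tend to $1$. After rescaling, dominated convergence gives

$$G_{ac}\longrightarrow\exp\int_{S^1}\Big(\frac1{(x-z)(y-\bar z)}-\frac1{|z|^2}\Big)dA.\tag{6.2}$$

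It remains to identify this limit. For a curve $\mathcal C$ oriented upwards, put

$$\mathcal I(\mathcal C)=\frac1{2\pi i}\int_{\mathcal C}\Big(\frac{\log(x-\bar z)}{z-y}-\frac{\log(-\bar z)}z\Big)dz .$$

With $\mu^2=2$, the planar solution of [1], as stated in [2, Theorem 1], is

$$G(x,y)=\frac2{2+x+y}\exp\Big(\mathcal I\big(R^1(i\mathbb R)\big)-\mathcal I(-1+i\mathbb R)\Big).$$

On the line $-1+i\mathbb R$ we have $\bar z=-2-z$. Closing the contour to the right gives $\mathcal I(-1+i\mathbb R)=\log\frac2{2+x+y}$, which cancels the prefactor.

The integrand of $\mathcal I$ is $O(|z|^{-2}\log|z|)$ at infinity, so Green's formula applies on $S^1$. As $S^1$ is symmetric under conjugation, it identifies $\mathcal I(R^1(i\mathbb R))$ with the area integral in (6.2). The limit in (6.2) is therefore $G(x,y)$. ∎

## References

1. H. Grosse, A. Hock, R. Wulkenhaar, *Solution of all quartic matrix models*, arXiv:1906.04600.
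2. H. Grosse, A. Hock, R. Wulkenhaar, *Solution of the self-dual $\Phi^4$ QFT-model on four-dimensional Moyal space*, JHEP 01 (2020) 081, arXiv:1908.04543.
3. H. Grosse, R. Wulkenhaar, *Renormalisation of $\phi^4$-theory on noncommutative $\mathbb R^4$ in the matrix base*, Commun. Math. Phys. 256 (2005).
4. M. Disertori, R. Gurau, J. Magnen, V. Rivasseau, *Vanishing of beta function of non commutative $\Phi^4_4$ theory to all orders*, Phys. Lett. B 649 (2007), arXiv:hep-th/0612251.
5. J. Branahl, A. Hock, *Complete solution of the LSZ model via topological recursion*, Commun. Math. Phys. 401 (2023).
6. Z. Wang, *Constructive renormalization of the 2-dimensional Grosse–Wulkenhaar model*, Ann. Henri Poincaré 19 (2018).
7. C. Song, H. Weber, R. Wulkenhaar, *Stochastic quantization of $\lambda\phi^4_2$-theory in 2-d Moyal space*, arXiv:2502.02355.
8. M. Aizenman, H. Duminil-Copin, *Marginal triviality of the scaling limits of critical 4D Ising and $\phi^4_4$ models*, Ann. of Math. 194 (2021).
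9. A. Hock, J. Lindner, R. Wulkenhaar, *Universal $x$-$y$ duality in equivariant topological recursion and quartic Kontsevich model*, arXiv:2611.08018.
10. S. Nishigaki, A. Kamenev, *Replica treatment of non-Hermitian disordered Hamiltonians*, J. Phys. A 35 (2002).
11. J. T. Chalker, B. Mehlig, *Eigenvector statistics in non-Hermitian random matrix ensembles*, Phys. Rev. Lett. 81 (1998).
12. B. Eynard, A. Prats Ferrer, *2-matrix versus complex matrix model, integrals over the unitary group as triangular integrals*, Commun. Math. Phys. 264 (2006).
13. Y. Ameur, H. Hedenmalm, N. Makarov, *Berezin transform in polynomial Bergman spaces*, Comm. Pure Appl. Math. 63 (2010).
14. J. B. Hough, M. Krishnapur, Y. Peres, B. Virág, *Zeros of Gaussian Analytic Functions and Determinantal Point Processes*, AMS, 2009.
15. E. C. Titchmarsh, *The Theory of Functions*, 2nd ed., Oxford, 1939.
16. L. Hörmander, *$L^2$ estimates and existence theorems for the $\bar\partial$ operator*, Acta Math. 113 (1965). For singular weights, see J.-P. Demailly, Ann. Sci. École Norm. Sup. 15 (1982).
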